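# Osgood's theorem in Hilbert space: true for homeomorphisms, false for bijections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the question of whether a holomorphic bijection between open subsets of complex Banach spaces must have a holomorphic inverse. It need not: there is a continuous polynomial bijection of $\ell_2$, of degree two, whose inverse is nowhere continuous. There is also a polynomial bijection from $\ell_2$ onto every separable infinite-dimensional Banach space, and another between their open unit balls. In the opposite direction, every holomorphic homeomorphism between open subsets of Hilbert spaces is biholomorphic.

## 1. Introduction

All Banach spaces are complex, all polynomials are continuous, and $B_X$ is the open unit ball of $X$.

By Osgood's theorem, a holomorphic bijection between open subsets of $\mathbb C^n$ has a holomorphic inverse. By Banach's theorem, a bounded linear bijection between Banach spaces has a bounded inverse. It is a long-standing question whether their common generalization holds.

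> If $f:U\to V$ is a holomorphic bijection between open subsets of Banach spaces, is $f^{-1}$ holomorphic?

**Previous results.** Suffridge [Su] found an injective holomorphic map with discontinuous inverse, but the question for maps onto open sets remained. Krikorian [Kr] constructed a continuous bijection of the ball of $\ell_\infty$ that is not a homeomorphism. Abts [Ab] gave a positive answer for Fredholm maps of index zero.

In their study of composition operators, Dimant, García-Lirola, Guerrero-Viu and Procházka [DGGP, §3.2] gave a positive answer when $f$ is bi-Lipschitz. They note that it seems to be unknown whether the assumption on $f^{-1}$ can be dropped. I know of no later progress.

**New results.** The question has two parts: whether the inverse is continuous, and whether a continuous inverse is holomorphic. We answer both in Hilbert space.

**Theorem A.** *Every holomorphic homeomorphism between open subsets of Hilbert spaces is biholomorphic. The same holds for open sets $U\subset X$ and $V\subset Y$ in Banach spaces satisfying*
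$$\tfrac12\big(\|x+u\|^q+\|x-u\|^q\big)\ge \|x\|^q+c\|u\|^q\qquad(x,u\in X),\tag{1}$$
$$\tfrac12\big(\|y+v\|^p+\|y-v\|^p\big)\le \|y\|^p+C\|v\|^p\qquad(y,v\in Y),\tag{2}$$
*for some $c,C>0$ and $1<p\le 2\le q<2p$.*

Hilbert spaces have $p=q=2$. The space $L_r$ has $p=\min(r,2)$ and $q=\max(r,2)$ [BCL], so the theorem covers $X=Y=L_r$ for $1<r<4$.

**Theorem B.** *There is a bijective polynomial $P:\ell_2\to\ell_2$ of degree two whose inverse is discontinuous at every point.*

The degree is optimal, by Banach's theorem. Holomorphic bijections need not even preserve the isomorphism class of the space.

**Theorem C.** *Let $Y$ be any separable infinite-dimensional Banach space. Let $X$ be a separable Banach space admitting a bounded noncompact operator into some $\ell_r$, $1\le r<\infty$.*

*(a) There is a polynomial bijection of $X$ onto $Y$.*

*(b) Every nonempty open set $U\subset X$ is mapped bijectively onto $Y$ by some entire map $X\to Y$.*

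*(c) There is a polynomial $\ell_2\to Y$ mapping $B_{\ell_2}$ bijectively onto $B_Y$.*

*In each case the inverse can be taken to be nowhere continuous.*

For example, $X$ can be $\ell_r$ or $L_r[0,1]$ with $1\le r<\infty$, or $C[0,1]$. Part (c) gives a Lipschitz holomorphic bijection of the Hilbert ball onto itself that is not biholomorphic. This answers the question in the exact setting of [DGGP]. I do not know whether Theorem A holds for all Banach spaces.

**Methods.** For Theorem A, a variational argument gives a maximum principle on the preimage of a complex line. Rudin's converse of the maximum principle then gives holomorphy.

For Theorems B and C, we use the branches of a tree in the domain to hit, exactly once, each value missed by the rest of the domain. The missed set depends on the tree, so we need a fixed-point argument, modelled on Kleene's recursion theorem.

Coding vectors by branches comes from the smooth and polynomial *surjections* of Bates [Ba] and Hájek [Ha], and the hypothesis on $X$ in Theorem C is Hájek's. The flexibility of zero sets in Banach spaces goes back to Douady. Closed sets are used to fill Borel complements, for a different problem, in [NP].

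## 2. Proof of Theorem A

We use two classical theorems.

**Stegall's variational principle** [St; Ph, Chapter 5]. *Let $B$ be a closed ball in a reflexive space $X$, and let $\Psi:B\to\mathbb R$ be upper semicontinuous and bounded above. There are $x^*\in X^*$ of arbitrarily small norm such that $\Psi+\operatorname{Re}x^*$ attains its maximum on $B$.*

**Rudin's theorem** [Ru, Theorem 12.13]. *Let $\mathcal M$ be a vector space of continuous functions on a closed disc. Suppose that $\mathcal M$ contains $1$, is stable under multiplication by the coordinate $\zeta$, and that each of its elements attains its maximum modulus on the boundary circle. Then its elements are holomorphic in the open disc.*

By (1), $X$ is uniformly convex, hence reflexive. Let $f:U\to V$ be a holomorphic homeomorphism and put $g=f^{-1}$. Since $g$ is continuous, it suffices to prove that $\zeta\mapsto x^*(g(y_0+\zeta v))$ is holomorphic near $0$ for all $y_0\in V$, $v\ne0$ and $x^*\in X^*$ [Mu, §8].

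Translate so that $y_0=0$. Choose $y^*\in Y^*$ with $y^*(v)=1$, and write
$$f(x)=\lambda(x)v+G(x),\qquad \lambda=y^*\circ f .$$
Choose a closed ball $B\subset U$ centred at $g(0)$. For small $r>0$, the closed set
$$W=\{\zeta v+w:\ |\zeta|\le r,\ w\in\ker y^*,\ \|w\|\le r\}$$
satisfies $W\subset V$ and $g(W)\subset B$. Then $\Omega=g(W)=B\cap f^{-1}(W)$ is closed and bounded. Put $\gamma(\zeta)=g(\zeta v)$ for $|\zeta|\le r$.

**Claim.** *If $h:U\to\mathbb C$ is holomorphic and bounded on $\Omega$, then $\operatorname{Re}h\circ\gamma$ attains its maximum on $|\zeta|=r$.*

The claim implies the theorem. Multiplying $h$ by unimodular constants gives the same statement for $|h\circ\gamma|$. Since $\lambda(\gamma(\zeta))=\zeta$, Rudin's theorem applies to the space of all such functions $h\circ\gamma$. This space contains every $x^*\circ\gamma$.

*Proof of the claim.* Suppose it fails. After an affine change of $h$, we have $\operatorname{Re}h\circ\gamma\le0$ on the circle and $\operatorname{Re}h(\gamma(\zeta_0))=4$ for some $\zeta_0$.

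*Step 1: an interior maximum.* By continuity of $g$ and compactness of the circle, there is $\delta\in(0,r)$ such that
$$x\in\Omega,\quad |\lambda(x)|=r,\quad \|G(x)\|\le\delta\quad\Longrightarrow\quad \operatorname{Re}h(x)\le1 .$$
Choose $\varepsilon,K>0$ with $\varepsilon\|x\|^q\le1$ on $\Omega$ and $K\delta^p\ge\sup_\Omega|h|$. Set
$$\Phi(x)=\operatorname{Re}h(x)+\varepsilon\|x\|^q-K\|G(x)\|^p .$$
Then $\Phi(\gamma(\zeta_0))\ge4$. On the other hand, $\Phi\le2$ at every point of $\Omega$ where $|\lambda|=r$ or $\|G\|=r$.

Define $\Psi=\max(\Phi,2)$ on $\Omega$ and $\Psi=2$ on $B\setminus\Omega$. This function is bounded and upper semicontinuous. By Stegall's principle there is $x^*$, with $|x^*|\le\frac12$ on $B$, such that $\Psi+\operatorname{Re}x^*$ attains its maximum at some $x_0$.

We have $\Psi(x_0)\ge3$. Hence $\Psi(x_0)=\Phi(x_0)$, and $x_0$ lies in the open set $\{x\in U:|\lambda(x)|<r,\ \|G(x)\|<r\}\subset\Omega$. So $x_0$ is a local maximum of $\Phi+\operatorname{Re}x^*$.

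*Step 2: $dG(x_0)$ is bounded below.* Let $\|u\|=1$ and let $t>0$ be small, independently of $u$. Let $\omega$ be uniformly distributed on the unit circle, and put
$$w=G(x_0+t\omega u)-G(x_0).$$
Holomorphy gives $\mathbb Ew=0$. The Cauchy estimates give $\|w\|\le t\|dG(x_0)u\|+Mt^2$, with $M$ independent of $u$ and $t$.

If $w'$ is an independent copy of $w$, then $w-w'$ is symmetric. Jensen's inequality and (2) yield
$$\mathbb E\|G(x_0)+w\|^p\le \mathbb E\|G(x_0)+w-w'\|^p\le\|G(x_0)\|^p+2^pC\big(t\|dG(x_0)u\|+Mt^2\big)^p .$$
By (1), $\mathbb E\|x_0+t\omega u\|^q\ge\|x_0\|^q+ct^q$. The function $\operatorname{Re}(h+x^*)$ has the mean value property. Averaging the inequality that expresses maximality at $x_0$ therefore gives
$$\varepsilon ct^q\le 2^pCK\big(t\|dG(x_0)u\|+Mt^2\big)^p .$$
Thus $\|dG(x_0)u\|\ge c't^{q/p-1}-Mt$, where $c'>0$ is independent of $u$ and $t$. Since $q<2p$, the right side is positive for a small fixed $t$.

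*Step 3: contradiction.* Since $dG$ is continuous and $dG(x_0)$ is bounded below, the mean value inequality shows that $G$ is injective near $x_0$. But the distinct points $g(f(x_0)+\zeta v)$ tend to $x_0$ as $\zeta\to0$, and $G$ takes the value $G(x_0)$ at all of them. ∎

## 3. A selection principle

We use the following facts about Polish spaces [Ke, 13.7, 15.1, 18.10].

* Every Borel set is the image of a closed subset of $\mathbb N^{\mathbb N}$ under a continuous injection.
* The image of a Borel set under a Borel map that is countable-to-one on that set is Borel (Lusin–Novikov).

### The tree

Suppose we are given:

* a separable Banach space $Y$ and an open set $V\subset Y$ containing $0$;
* subspaces $E_1\subset E_2\subset\cdots$ of $Y$ with dense union;
* continuous functions $\rho_k:V\to(0,2^{-k}]$, for $k\ge2$.

Fix a countable set $D\subset\bigcup_n E_n$ that contains $0$ and is dense in $Y$. Give $D$ the discrete topology and put
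$$\Sigma=\{(y_k)\in D^{\mathbb N}:\ y_1\in V,\ \|y_k\|<\rho_k(y_1)\text{ for }k\ge2\},\qquad \mathcal B=\Sigma\times\mathbb N^{\mathbb N}.$$
The space $\mathcal B$ is Polish. We view its elements, called *branches*, as sequences of pairs $(y_k,i_k)$.

A *node* is an initial segment $((y_1,i_1),\dots,(y_k,i_k))$ of a branch, with $k\ge1$. It has *level* $k$, *label* $y_k$ and *first label* $y_1$. For $k\ge2$, its *parent* is obtained by deleting the last pair.

Number the nodes $1,2,\dots$ so that parents precede their children and the label $d_n$ of node $n$ satisfies
$$d_n\in E_n,\qquad \|d_n\|\le n.\tag{3}$$
To do this, start with any list of the nodes. Give the number $n$ to the first unnumbered node whose label satisfies (3) and whose parent, if any, is already numbered. Such a node exists, because infinitely many nodes of level one have label $0$. Induction on the level shows that every node is eventually numbered.

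We identify nodes with their numbers. Write $|n|$ for the level of $n$ and $\hat d_n$ for its first label. Write $m\preceq n$ if $m$ is an initial segment of $n$, and $n\in\alpha$ if $n$ is an initial segment of the branch $\alpha$. Define the continuous map
$$\pi:\mathcal B\to Y,\qquad\pi(\alpha)=\sum_{n\in\alpha}d_n .$$
For $\theta\in\Theta=\{0,1\}^{\mathbb N}$, put
$$\mathcal B_\theta=\{\alpha\in\mathcal B:\ \theta_n=0\text{ for all }n\in\alpha\}.$$

**Lemma 1.** *For every Borel set $S\subset\Theta\times V$ there is $\theta\in\Theta$, vanishing at all nodes of level one, such that $\pi$ maps $\mathcal B_\theta$ bijectively onto $S_\theta=\{y:(\theta,y)\in S\}$.*

*Proof.* Enumerate $D$. Given $y\in V$, let $y_1$ be the first element of $D\cap V$ with $\|y-y_1\|<\rho_2(y_1)$. For $k\ge2$, let $y_k$ be the first element of $D$ with
$$\|y_k\|<\rho_k(y_1),\qquad \|y-y_1-\dots-y_k\|<\rho_{k+1}(y_1).$$
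This defines a Borel injection $\sigma:V\to\Sigma$ such that the terms of $\sigma(y)$ sum to $y$.

The set $\{(\theta,\sigma(y)):(\theta,y)\in S\}$ is Borel. It is therefore the image of a closed subset of $\mathbb N^{\mathbb N}$ under a continuous injection. The graph of this injection is a closed set
$$\Gamma\subset\Theta\times\Sigma\times\mathbb N^{\mathbb N}=\Theta\times\mathcal B.$$
For every $\theta$, the map $\pi$ sends the section $\Gamma_\theta$ bijectively onto $S_\theta$.

Now define $\theta$ recursively. Put $\theta_n=0$ if $|n|=1$, or if there is $(\theta',\alpha')\in\Gamma$ with $n\in\alpha'$ and $\theta'_m=\theta_m$ for all $m<n$. Otherwise put $\theta_n=1$.

If $\alpha\in\Gamma_\theta$, then $(\theta,\alpha)$ itself is a witness at every $n\in\alpha$, so $\alpha\in\mathcal B_\theta$. Conversely, if $\alpha\in\mathcal B_\theta$, the witnesses at the successive nodes of $\alpha$ converge to $(\theta,\alpha)$. Since $\Gamma$ is closed, $\alpha\in\Gamma_\theta$. Hence $\mathcal B_\theta=\Gamma_\theta$. ∎

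**Proposition 2.** *Let $U$ be an open subset of a separable Banach space, let $a:\mathcal B\to U$ be a continuous injection, and put $A_\theta=a(\mathcal B_\theta)$. Let $(\theta,x)\mapsto F_\theta(x)$ be a Borel map $\Theta\times U\to Y$. Suppose that, for every $\theta$:*

*(i) $F_\theta(a(\alpha))=\pi(\alpha)$ for all $\alpha\in\mathcal B_\theta$;*

*(ii) $F_\theta$ is countable-to-one on $U\setminus A_\theta$.*

*Then there is $\theta$, vanishing at all nodes of level one, such that $F_\theta$ maps $A_\theta$ bijectively onto $V\setminus F_\theta(U\setminus A_\theta)$. In particular, $F_\theta(U)\supset V$, and no point of $A_\theta$ shares its value with another point of $U$.*

*Proof.* The set $\{(\theta,x):x\in A_\theta\}$ is a continuous injective image of a closed subset of $\Theta\times\mathcal B$, so it is Borel. By (ii) and Lusin–Novikov, the set $\{(\theta,F_\theta(x)):x\in U\setminus A_\theta\}$ is Borel. Apply Lemma 1 to the part of $\Theta\times V$ outside this set, and use (i). ∎

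## 4. Proof of Theorem B

### The polynomials

Let $Y$ be the Hilbert sum of the spaces $Y_n=\mathbb C^n\oplus\mathbb C$, $n\ge1$. It is isometric to $\ell_2$. Put $f_n=(0,1)\in Y_n$. Build the tree with
$$V=Y,\qquad E_n=Y_1\oplus\dots\oplus Y_{n-1},\qquad \rho_k=8^{-k}.$$

Let $(e_n)$ be the unit basis of $\ell_2$. Identify $\mathbb C^n$ with the span of $e_1,\dots,e_n$, and write $z_{\le n}$ for the projection of $z$ onto it. Define
$$R_n=1+\|\hat d_n\|,\qquad \tau_n=2^{-|n|}R_n,\qquad b_n=\sum_{m\preceq n}\tau_me_m,\qquad a(\alpha)=\sum_{n\in\alpha}\tau_ne_n .$$
Then $b_n\in\mathbb C^n$ and $\|b_n\|\le R_n$. The map $a:\mathcal B\to\ell_2$ is a continuous injection.

Put $c_n=2^{-|n|}8^{-n}f_n$ and
$$v_n=\begin{cases}\tau_n^{-2}d_n&\text{if }|n|=1,\\ \tau_n^{-2}(d_n-c_m)&\text{if }n\text{ has parent }m.\end{cases}$$
At level one, $\|v_n\|\le4/R_n$. At level $k\ge2$, we have $\|d_n\|\le8^{-k}$, and $\|c_m\|\le4\cdot8^{-k}$ because $m\ge k-1$. Thus in all cases
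$$v_n\in E_n,\qquad \|v_n\|\le 8\cdot2^{-|n|}/R_n\le4/R_n.\tag{4}$$

Given $\theta$, put $\eta_n=8^{-n}$ if $\theta_m=0$ for all $m\preceq n$, and $\eta_n=1$ otherwise. Define
$$P_\theta(z)=\sum_nz_n^2v_n+\sum_n\frac{z_n}{R_n}\,\big(z_{\le n}-b_n,\ \eta_n\big),\tag{5}$$
where the $n$-th term of the second sum lies in $Y_n$.

The first sum converges absolutely and has norm at most $4\|z\|^2$. The second is orthogonal and has norm at most $\|z\|(\|z\|+2)$. So $P_\theta$ is a continuous polynomial of degree at most two. The partial sums are continuous in $(\theta,z)$, so $P_\theta(z)$ is Borel in $(\theta,z)$.

Let $\alpha\in\mathcal B_\theta$ and $z=a(\alpha)$. For $n\in\alpha$ we have $z_{\le n}=b_n$, so the second sum in (5) is $\sum_{n\in\alpha}c_n$. The first is $\sum_{n\in\alpha}d_n-\sum_{n\in\alpha}c_n$. Hence $P_\theta(a(\alpha))=\pi(\alpha)$, which is condition (i) of Proposition 2.

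### Points with the same value

Fix any $\theta\in\Theta$ and $z\in\ell_2$. For $h\in\ell_2$,
$$P_\theta(z+h)-P_\theta(z)=\sum_n(2z_n+h_n)h_nv_n+\sum_n\frac{\Delta_n(h)}{R_n},\tag{6}$$
where
$$\Delta_n(h)=\big(h_n(z_{\le n}-b_n)+(z_n+h_n)h_{\le n},\ \eta_nh_n\big)\in Y_n .$$

Suppose that $P_\theta(z+h)=P_\theta(z)$. Projecting (6) onto $\bigoplus_{n\ge N}Y_n$ kills $v_n$ for $n\le N$. By (4) and Cauchy–Schwarz,
$$\sum_{n\ge N}\frac{\|\Delta_n(h)\|^2}{R_n^2}\le\varepsilon_N\sum_{n>N}\frac{|h_n|^2}{R_n^2},\qquad \varepsilon_N=16\sum_{n>N}|2z_n+h_n|^2\longrightarrow0.\tag{7}$$

**Lemma 3.** *Suppose that $h_n\neq0$ and $\|\Delta_n(h)\|/|h_n|\to0$ along an infinite set of indices. Then, along a subsequence, $(z_n+h_n)/h_n$ converges to some $\lambda\in\mathbb C$, and $b_n$ converges in norm to $z+\lambda h$. Moreover, $z+\lambda h\in A_\theta$.*

*Proof.* Put $\lambda_n=(z_n+h_n)/h_n$. The hypothesis says that
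$$\|(z+\lambda_nh)_{\le n}-b_n\|\to0,\qquad\eta_n\to0 .$$
Fix $j$ with $h_j\ne0$. The $j$-th coordinate of $b_n$ is $0$ or $\tau_j$, so $(\lambda_n)$ is bounded. Pass to a subsequence with $\lambda_n\to\lambda$. Then $b_n\to z+\lambda h$ in norm.

For each $k$, the part of $b_n$ supported on nodes of level $k$ is either $0$ or some $\tau_me_m$ with $|m|=k$. These vectors are $2^{-k}$-separated, so that part is eventually constant. It cannot be eventually zero: otherwise $b_n$ itself would be eventually constant, whereas the $b_n$ are distinct.

The eventual nodes at the successive levels therefore form a branch $\alpha$, and $z+\lambda h=a(\alpha)$. Since $\eta_n\to0$, we have $\theta_m=0$ for all $m\in\alpha$. ∎

**Lemma 4.** *Let $h\ne0$ and $P_\theta(z+h)=P_\theta(z)$. Then $h$ has infinite support, the line $z+\mathbb Ch$ meets $A_\theta$, and $z+h/2\notin A_\theta$.*

*Proof.* If $h_N$ were the last nonzero coordinate of $h$, then (7) would give $\eta_Nh_N=0$. So $h$ has infinite support.

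By (7), for every $N$ there is $n\ge N$ with $h_n\ne0$ and $\|\Delta_n(h)\|^2\le\varepsilon_N|h_n|^2$. Lemma 3 now shows that the line meets $A_\theta$.

Suppose that $z+h/2=a(\alpha)$. Then $2z_n+h_n$ equals $2\tau_n$ for $n\in\alpha$, and $0$ otherwise. The $n$-th coordinate of the $\mathbb C^n$-component of $\Delta_n(h)/R_n$ is $h_n(2z_n+h_n-\tau_n)/R_n$. Its modulus is $t_n:=2^{-|n|}|h_n|$. Taking this coordinate in (6) and using (4) gives
$$t_n\le16\sum_{j\in\alpha,\ j>n}2^{-|j|}t_j\qquad\text{for all }n.\tag{8}$$
Let $T=\sup\{t_n:n\in\alpha,\ |n|\ge5\}$, which is finite. By (8), $T\le T/2$, so $T=0$. Then (8) gives $t_n=0$ for all large $n$. This contradicts the infinite support of $h$. ∎

**Lemma 5.** *$P_\theta$ is at most two-to-one on $\ell_2\setminus A_\theta$.*

*Proof.* Suppose that $z$, $z+h$ and $z+k$ are distinct points outside $A_\theta$ with the same value.

If they were collinear, the quadratic polynomial $P_\theta$ would be constant on their line. By Lemma 4 this line contains a point of $A_\theta$. That point would be the midpoint of two distinct points with the same value, contrary to Lemma 4. So $h$ and $k$ are linearly independent.

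Add the inequalities (7) for $h$ and for $k$. As in Lemma 4, we obtain an infinite set of indices along which $(h_n,k_n)\ne(0,0)$ and
$$\|\Delta_n(h)\|+\|\Delta_n(k)\|=o(|h_n|+|k_n|).$$
After passing to a subsequence and possibly exchanging $h$ and $k$, we may assume that $|k_n|\le|h_n|$ and $k_n/h_n\to\kappa$. By Lemma 3 we may also assume that
$$z_n/h_n\to\lambda-1,\qquad b_n\to z+\lambda h\in A_\theta.$$
Since $\|\Delta_n(k)\|/|h_n|\to0$, passing to the limit in the first component gives
$$-\kappa\lambda h+(\lambda-1+\kappa)k=0 .$$
Thus $\kappa\lambda=0$ and $\lambda=1-\kappa$, so $\lambda\in\{0,1\}$. Then $z$ or $z+h$ lies in $A_\theta$, a contradiction. ∎

### Conclusion

By Lemma 5, Proposition 2 applies with $U=\ell_2$. Let $\theta$ be the parameter it provides, and put $P=P_\theta$. Then $P$ is surjective, and no point of $A_\theta$ shares its value with another point.

Suppose that $P(z+h)=P(z)$ with $h\ne0$. The polynomial $\zeta\mapsto P(z+\zeta h)$ has degree at most two and takes equal values at $0$ and $1$. It is therefore invariant under $\zeta\mapsto1-\zeta$. By Lemma 4, $z+\lambda h\in A_\theta$ for some $\lambda\ne\frac12$. This point shares its value with the different point $z+(1-\lambda)h$, a contradiction. So $P$ is bijective.

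Finally, let $y\in Y$. Choose distinct nodes $n$ of level one with $d_n\to y$. Since $\theta_n=0$ at these nodes,
$$P(\tau_ne_n)=d_n+c_n\longrightarrow y.$$
The vectors $\tau_ne_n$ are $\frac12$-separated, so $P^{-1}$ is discontinuous at $y$. ∎

## 5. Proof of Theorem C

### Coordinates

There are an integer $s\ge2$, a bounded basic sequence $(e_n)$ in $X$, and functionals $x\mapsto x_n$ on $X$ biorthogonal to $(e_n)$, such that
$$\sum_{n\ge1}|x_n|^s\le\|x\|^s.\tag{9}$$
For $X=\ell_2$ we take the usual basis and $s=2$.

In general, let $T:X\to\ell_r$ be noncompact. Choose a bounded sequence $(w_n)$ such that $(Tw_n)$ is separated and converges coordinatewise. By the Rosenthal–Dor theorem, we may assume that $(w_n)$ is weakly Cauchy or equivalent to the basis of $\ell_1$. Put $e_n=w_{2n}-w_{2n-1}$. By the Bessaga–Pełczyński selection principle, after passing to a subsequence, $(e_n)$ is basic and $(Te_n)$ is equivalent to the basis of $\ell_r$, with complemented span (see [AK]). Compose $T$ with the projection onto that span and take coordinates. Choosing an integer $s\ge\max(r,2)$ and rescaling gives (9).

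By [OP], $Y$ has a biorthogonal system whose vectors have norm one and dense span, and whose functionals are uniformly bounded. Index it as $(f_{n,j},f_{n,j}^*)$ with $n\ge0$ and $j\ge1$. Put
$$E_n=\operatorname{span}\{f_{m,j}:m<n,\ j\ge1\}.$$

### The three sets of data

In each case we specify $U$, $V$ and $\rho_k$, and build the tree of Section 3. We also specify weights $\tau_n>0$ and scalar polynomials $\psi_n$ and $\chi$. Then we put
$$a(\alpha)=\sum_{n\in\alpha}\tau_ne_n,\qquad L(x)=\sum_{n\ge1}\psi_n(x)d_n .$$

**(a)** Take $U=X$, $V=Y$, $\rho_k=2^{-2sk}$ and $\chi=1$. Put
$$\tau_n=2^{-|n|}(1+\|\hat d_n\|),\qquad \psi_n(x)=(x_n/\tau_n)^{2s}.$$

**(b)** Translate so that $0\in U$. Choose $\delta>0$ such that $U$ contains the closed ball about $0$ of radius $\delta\sup_n\|e_n\|$. Take $V=Y$, $\rho_k=2^{-2sk}$, $\chi=1$ and $\tau_n=\delta2^{-|n|}$. Put
$$\psi_n(x)=(x_n/\tau_n)^{2s+n}\ \text{ if }|n|=1,\qquad \psi_n(x)=(x_n/\tau_n)^{2s}\ \text{ if }|n|\ge2.$$

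**(c)** Take $U=B_{\ell_2}$ and $V=B_Y$. For $y\in V$ put
$$t(y)=\Big(\frac{1+\|y\|}2\Big)^{1/5},\qquad\rho_k(y)=\tfrac12\big((1-t(y))2^{-k}\big)^4.$$
Write $t_n=t(\hat d_n)$. Let $\tau_n=t_n$ at level one, and $\tau_n=(1-t_n)2^{-|n|}$ at higher levels. With $\beta(x)=\sum_{|n|=1}x_n^2$, put
$$\psi_n(x)=\frac{1+\beta(x)}{1+t_n^2}\Big(\frac{x_n}{\tau_n}\Big)^4,\qquad \chi=\frac{(1-\beta)^2}{16}.$$

In all three cases the following properties hold.

1. The map $a$ is a continuous injection into $U$, and $\chi$ has no zero in $U$.
2. $\|\psi_n(x)d_n\|\le C(x)|x_n|^{2s}$, where $C$ is locally bounded on $X$ and independent of $n$.
3. $L(a(\alpha))=\pi(\alpha)$ for every branch $\alpha$.
4. For nodes $n$ of level one, the weights $\tau_n$ are bounded below, $\tau_ne_n\in U$, and $L(\tau_ne_n)=d_n$.

We check property 2. In (a), $\|d_n\|/\tau_n^{2s}\le4^s$.

In (b), the same quotient is at most $\delta^{-2s}$ when $|n|\ge2$. On any fixed ball of radius $\delta/8$, (9) gives $|x_n/\tau_n|\le\frac12$ for all large $n$ of level one. The extra exponent $n$ then absorbs the bound $\|d_n\|\le n$ from (3).

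In (c), use $t^4(1+t^2)\ge2t^5$ at level one, and the definition of $\rho_k$ at higher levels. This gives
$$\|\psi_n(x)d_n\|\le\tfrac12|1+\beta(x)|\,|x_n|^4.\tag{10}$$

Properties 1, 3 and 4 follow directly from the definitions. By property 2, the partial sums of $L$ are locally uniformly bounded and converge pointwise. So $L$ is entire. It is a polynomial in (a) and (c), where the degrees of the $\psi_n$ are bounded.

### Equations for $A_\theta$

Adjoin a root $0$ whose children are the nodes of level one, and set $x_0=\tau_0=1$. Since $X$ is separable, there is a countable set $\Lambda\subset X^*$ whose common kernel is the closed span of $(e_n)$. Consider the following countable family of polynomials:
$$\ell(x)\quad(\ell\in\Lambda),\qquad x_n(x_n-\tau_n),\quad\theta_nx_n\quad(n\ge1),$$
$$\sum_{m\text{ child of }n}\Big(\frac{x_m}{\tau_m}\Big)^s-\frac{x_n}{\tau_n}\quad(n\ge0).\tag{11}$$
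The polynomials (11) are continuous by (9), since the weights of the children of any fixed node are bounded below.

The common zero set of this family is exactly $A_\theta$. Points of $A_\theta$ clearly satisfy all the equations. Conversely, at a common zero each $x_n/\tau_n$ is $0$ or $1$. By (11), a node with value $1$ has exactly one child with value $1$, and a node with value $0$ has none. So the nonzero coordinates form a single branch $\alpha$. The equations $\theta_nx_n=0$ give $\alpha\in\mathcal B_\theta$. Since $x$ lies in the closed span of the basic sequence $(e_n)$, we have $x=a(\alpha)$.

Fix a countable set $\Xi\subset X^*$ that separates points. List as $u_1,u_2,\dots$ all polynomials $q$ of the above family and all products $q\xi$ with $\xi\in\Xi$, in an order independent of $\theta$. Multiply them by positive constants, also independent of $\theta$, so that
$$|u_j(x)|\le2^{-j}\max(1,\|x\|)^{s+1}.$$
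Write $u(x)=(u_j(x))_j$. Then $u(x)=0$ exactly when $x\in A_\theta$. Moreover,
$$u(x')=\kappa\,u(x)\ne0\ \text{ for some }\kappa\in\mathbb C\quad\Longrightarrow\quad x'=x.\tag{12}$$
Indeed, choose $q$ in the family with $q(x')=\kappa q(x)\ne0$. Then $q(x')\xi(x')=\kappa q(x)\xi(x)$ gives $\xi(x')=\xi(x)$ for every $\xi\in\Xi$.

### The maps

Define
$$Q_\theta(x)=\sum_{n\ge0}\sum_{j\ge1}x_n^s\,u_j(x)f_{n,j},\qquad F_\theta=L+\chi Q_\theta .$$
The double series converges absolutely, and
$$\|Q_\theta(x)\|\le(1+\|x\|^s)\sum_j|u_j(x)|.\tag{13}$$
So $Q_\theta$ is a polynomial of degree at most $2s+1$. The map $(\theta,x)\mapsto F_\theta(x)$ is Borel, being a pointwise limit of continuous maps. Since $Q_\theta$ vanishes on $A_\theta$, property 3 gives condition (i) of Proposition 2.

**Lemma 6.** *For every $\theta$, the map $F_\theta$ is injective on $U\setminus A_\theta$.*

*Proof.* Let $x,x'\in U\setminus A_\theta$ have the same value. Put $\mu_n=\max(|x_n|,|x_n'|)^s$. This sequence is summable, and $\mu_0=1$.

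By (3), $f_{n,j}^*(d_m)=0$ for $m\le n$. Applying $f^*_{n,j}$ to $F_\theta(x)=F_\theta(x')$ and using property 2 gives
$$\big|x_n^s\chi(x)u_j(x)-(x_n')^s\chi(x')u_j(x')\big|\le C'\sum_{m>n}\mu_m^2,\tag{14}$$
with $C'$ independent of $n$ and $j$.

We can choose $n$ with $\mu_n>0$ so that $\mu_n^{-1}\sum_{m>n}\mu_m^2$ is arbitrarily small. If $(\mu_n)$ has finite support, take its last nonzero index. Otherwise, infinitely many $n$ satisfy $\mu_n=\max_{m\ge n}\mu_m$. For these $n$ the quotient is at most $\sum_{m>n}\mu_m$, which tends to zero.

Divide (14) by $\mu_n$ along such indices, and take a limit point $(\kappa,\kappa')$ of the pairs $(x_n^s,(x_n')^s)/\mu_n$. We obtain
$$\kappa\,\chi(x)u(x)=\kappa'\chi(x')u(x'),\qquad\max(|\kappa|,|\kappa'|)=1 .$$
Both $\chi(x)u(x)$ and $\chi(x')u(x')$ are nonzero, so both $\kappa$ and $\kappa'$ are nonzero. By (12), $x=x'$. ∎

### Conclusion

Proposition 2 and Lemma 6 give a parameter $\theta$ for which $F=F_\theta$ is injective on $U$ and $F(U)\supset V$. In (a) and (b) we have $V=Y$, so $F:U\to Y$ is bijective.

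In (c) it remains to check that $F(B_{\ell_2})\subset B_Y$. Let $\|x\|<1$. Then $|\beta(x)|<1$, so $b:=|1+\beta(x)|/2<1$. The parallelogram law gives $|1-\beta(x)|^2\le4(1-b^2)$. By (10) and (13),
$$\|F(x)\|\le b+2|\chi(x)|\le b+\frac{1-b^2}{2}=1-\frac{(1-b)^2}{2}<1 .$$

Finally, in any of the three cases, fix $y\in V$. Choose distinct nodes $n$ of level one with $d_n\to y$. The points $\tau_ne_n\in U$ form a bounded sequence, which is separated by (9) and property 4.

Each fixed polynomial in the family defining $A_\theta$ vanishes at $\tau_ne_n$ for all but at most one of these $n$. The same is then true of each $u_j$. By (13) and dominated convergence, $Q_\theta(\tau_ne_n)\to0$. Since $\chi$ is bounded on bounded sets, property 4 gives $F(\tau_ne_n)\to y$. Hence the inverse of $F|_U$ is discontinuous at $y$. ∎
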